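\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tL}{\widetilde\Lambda}

\title[Complete intersections and the Shafarevich conjecture]{Complete intersections in abelian varieties and the Shafarevich conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Shafarevich conjecture for smooth complete intersections of ample divisors in an abelian variety, in every dimension and codimension. The main step is to show that in dimension at least two the derived Tannaka group of such a variety, taken modulo its stabiliser, is the full special linear, orthogonal or symplectic group. The proof combines the Eulerian formula for the $\chi_y$-genus of theta divisors with the geometry of the Gauss map. In particular, we remove the numerical exceptions from the theorem of Lawrence and Sawin on surfaces in abelian threefolds.
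\end{abstract}

\maketitle

\section{Introduction}

The Shafarevich conjecture for a class of varieties asserts that only finitely many of them, with given numerical invariants, are defined over a given number field and have good reduction outside a given finite set of places. Faltings \cite{F} proved it for curves and abelian varieties.

Lawrence and Sawin \cite{LS}, using the method of Lawrence and Venkatesh \cite{LV}, proved it for smooth ample divisors $X$ in an abelian variety $A$ of dimension $g\ge4$. For $g=3$ they had to assume that $X^3$ is not divisible by any term of a certain infinite sequence of binomial coefficients, beginning with $\binom{25}{5}$. At the other extreme, subvarieties of dimension $d<(g-1)/2$ with ample normal bundle were treated, under numerical conditions, by Kr\"amer and Maculan \cite{KM}, building on their work with Javanpeykar and Lehn \cite{JKLM}; see also \cite{KLM}. Lu \cite{Lu} extended the combinatorial method of \cite{LS} to certain complete intersections. To our knowledge, the problem for arbitrary complete intersections with $d\ge(g-1)/2$ has remained open.

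We solve it here. The missing ingredient is the reductive {\it Tannaka group} $G_X\subset GL(V)$, which controls the convolution powers of the perverse sheaf $\C_X[d]$ on $A$ \cite{KW}. Here
$$\dim V=N=(-1)^d\chi(X).$$
We write $G_X^*$ for the derived group of the identity component of $G_X$.

By a {\it complete intersection} we mean a smooth subvariety of codimension $r\geq 1$ which is the scheme-theoretic intersection of $r$ ample divisors. The divisors may be singular, and their classes need not be proportional. A {\it virtual complete intersection} is a subvariety whose preimage under some isogeny is a complete intersection. An example is the quotient of a complete intersection by its stabiliser $\{a\in A: X+a=X\}$. We call $X$ {\it symmetric} if $X=a-X$ for some $a\in A$.

\begin{Theorem}\label{big}
Let $X$ be a virtual complete intersection of dimension $d\ge2$ with trivial stabiliser in a complex abelian variety. Then
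$$
G_X^*=\begin{cases}
SL(V)&\text{if $X$ is not symmetric,}\\
SO(V)&\text{if $X$ is symmetric and $d$ is even,}\\
Sp(V)&\text{if $X$ is symmetric and $d$ is odd.}
\end{cases}
$$
\end{Theorem}

We follow \cite{LS} in comparing the Hodge numbers of $X$ with the list of minuscule representations. The Hodge numbers come from the work of Buchstaber and Veselov \cite{BV}, who identified the exponential of the $\chi_y$-genus with the generating series of the theta divisors, whose genera are the Eulerian polynomials. It follows that the Hodge distribution of a complete intersection is a mixture of convolutions of Eulerian distributions. This gives bounds which do not depend on the divisors, and which we use to exclude the spin and exceptional groups.

Exterior powers cannot be excluded by Hodge numbers alone, and this is the origin of the exceptions in \cite{LS}. Our second result deals with them for all subvarieties with ample normal bundle. For $d<(g-1)/2$ it was proved in \cite{JKLM}.

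\begin{Theorem}\label{wedge}
Let $g\ge3$, and let $X\subset A$ be a smooth irreducible proper subvariety of positive dimension, with ample normal bundle and trivial stabiliser. If $G_X^*$ is the image of $SL_m$ acting on $V=\bigwedge^k\C^m$, where $2\le k\le m/2$, then $X$ is isomorphic to the $k$-th symmetric power of a curve.
\end{Theorem}

For the arithmetic application, let $K$ be a number field, $\Sigma$ a finite set of places and $\mathcal A$ an abelian scheme over $\mathcal O_{K,\Sigma}$ with generic fibre $A$. A subvariety of $A$ has {\it good reduction outside} $\Sigma$ if its closure in $\mathcal A$ is smooth over $\mathcal O_{K,\Sigma}$.

\begin{Theorem}\label{shaf}
Fix ample classes $\phi_1,\dots,\phi_r\in NS(A_{\bar K})$, where $1\le r<\dim A$. Up to translation by $A(K)$, there are only finitely many subvarieties $X\subset A$ over $K$ with good reduction outside $\Sigma$ such that $X_{\bar K}$ is a complete intersection of divisors in these classes.
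\end{Theorem}

The passage from Theorem \ref{big} to Theorem \ref{shaf} uses a non-density theorem from \cite{JKLM,KM}, which we quote in Section 6.

\section{Theta divisors and Hodge numbers of complete intersections}

In Sections 2--5 the ground field is $\C$, $\dim A=g$, $\dim X=d$ and $r=g-d$.

Let $X$ be a virtual complete intersection. Its normal bundle is ample, and by adjunction its canonical class lies in the image of $H^2(A,\Q)$. By the Lefschetz theorem for local complete intersections \cite{GM}, applied to one divisor at a time in the covering abelian variety, the pair $(A,X)$ is $d$-connected. Put$$a_p=(-1)^{d-p}\chi(X,\Omega^p_X),\qquad \sum_{p=0}^d a_p=N,\qquad a_p=a_{d-p},$$
and consider the variance
$$\sigma^2=\frac1N\sum_{p=0}^d a_p\Big(p-\frac d2\Big)^2.$$

Recall that the Eulerian polynomial $\mathsf A_n(y)=\sum_j \mathsf A_{n,j}y^j$ counts the permutations in $S_n$ by their number of descents. By \cite{BV}, the smooth theta divisor $\Theta^n$ has $\chi_{-y}(\Theta^n)=(-1)^n\mathsf A_{n+1}(y)$, and the characteristic series $Q$ of this genus satisfies
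$$\frac z{Q(z)}=\sum_{n\ge0}\chi_{-y}(\Theta^n)\frac{z^{n+1}}{(n+1)!}.$$
The tangent bundle of $A$ is trivial, so the genus of $X=D_1\cap\dots\cap D_r$ equals $\int_A\prod_i D_i/Q(D_i)$. Thus
\begin{equation}\label{mix}
\sum_p a_py^p=\sum_{k_1+\dots+k_r=d}\big(D_1^{k_1+1}\cdots D_r^{k_r+1}\big)\prod_{i=1}^r\frac{\mathsf A_{k_i+1}(y)}{(k_i+1)!}.
\end{equation}
For translates of a theta divisor and $y=0$ this is the formula of \cite{BV} expressing the Todd genus through the face numbers of the permutohedron.

\begin{prop}\label{hodge}
For a virtual complete intersection of dimension $d\ge2$ we have
\begin{equation}\label{var}
\sigma^2<\frac d4,\qquad \sigma^2\le\frac{d+2r}{12},
\end{equation}
\begin{equation}\label{ext}
\binom{g-1}{d}\le a_0<\frac N{2^d},
\end{equation}
\begin{equation}\label{square}
\sum_pa_p^2\le\frac{N^2}2.
\end{equation}
\end{prop}

\begin{proof}
By the Lefschetz theorem $h^{0,j}(X)=\binom gj$ for $j<d$ and $h^{0,d}(X)\ge\binom gd$. The alternating sum gives $a_0\ge\binom{g-1}d$.

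The other claims involve only the ratios $a_p/N$, which do not change in \'etale covers, so we can use (\ref{mix}). All the intersection numbers there are positive. Hence $(a_p/N)$ is a mixture, with positive weights, of the distributions of sums of independent descent numbers in $S_{k_1+1},\dots,S_{k_r+1}$.

The descent number in $S_{k+1}$ has mean $k/2$ and, for $k\ge1$, variance $(k+2)/12$. So each sum has mean $d/2$ and variance $(d+2s)/12$, where $s\le\min(r,d)$ is the number of non-zero $k_i$. It vanishes with probability $\prod 1/(k_i+1)!\le2^{-d}$. For the term $(d,0,\dots,0)$ we have $s<d$, and the last inequality is strict. This proves (\ref{var}) and (\ref{ext}).

The $\ell^2$-norm is convex and does not increase under convolution with a probability distribution. So it is enough to check (\ref{square}) for the descent distribution of $S_n$, $n\ge2$. This distribution is symmetric. Its mass $c$ at the centre is zero for even $n$. For odd $n$ the recurrence
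$$\mathsf A_{n,j}=(j+1)\mathsf A_{n-1,j}+(n-j)\mathsf A_{n-1,j-1}$$
gives $c\le(n+1)/2n\le2/3$. The sum of squares is therefore at most $c^2+(1-c)^2/2\le1/2$.
\end{proof}

For complete intersections the inequality (\ref{square}) is also considered in \cite{KM}.

\section{Tannaka groups and the Gauss map}

Let $X\subset A$ be a smooth irreducible proper subvariety of positive dimension, with ample normal bundle and trivial stabiliser. Let $\PP\cong\PP^{g-1}$ be the space of lines in $H^0(A,\Omega_A^1)$ and
$$\Lambda=\{(x,\xi)\in X\times\PP:\ \xi|_{T_xX}=0\}.$$
This is a $\PP^{r-1}$-bundle over $X$. The {\it Gauss map} $\Lambda\to\PP$ is finite of degree $N$. Let $\tL\to\PP$ be its normal Galois closure, $\Gamma$ the Galois group, and $h$ the pullback of the hyperplane class to any of these varieties. The sheets of the Gauss map define $N$ distinct morphisms $x_1,\dots,x_N:\tL\to X$, which $\Gamma$ permutes transitively. Since the stabiliser of $X$ is trivial, no difference $x_i-x_j$ with $i\ne j$ is constant.

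We use the following known properties of $G_X$.

\begin{itemize}
\item[(a)] Let $L\subset A(\C)$ be the group generated by the values of $x_1,\dots,x_N$ at a very general point. Then $\Delta=\operatorname{Hom}(L,\C^*)$ embeds into $G_X$, and $V$ is the sum of its characters $x_i$. Each permutation of these characters by $\Gamma$ is induced by an element of the normaliser of $\Delta$ in $G_X$ \cite{Kr}.
\item[(b)] The group $\Delta$ meets every component of $G_X$. This follows from (a) and Weissauer's theorem \cite{W} that the representations of the component group are sums of skyscraper sheaves at torsion points.
\item[(c)] If $X$ is symmetric, then $G_X^*$ preserves a non-degenerate $(-1)^d$-symmetric form on $V$ (see \cite{KW2,JKLM}).
\item[(d)] If $V$ is irreducible under $G_X^*$, then $\C^*\cdot G_X^*$ has a cocharacter acting on $V$ with the weight $p$ of multiplicity $a_p$ (\cite{LS} for divisors, \cite{KLM} in general).
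\end{itemize}

The next statement is essentially in \cite{Kr,JKLM}. We include the argument since we need the relations exactly, and not only up to torsion.

\begin{prop}\label{dict}
The representation $V$ of $G_X^*$ is irreducible and minuscule. The maps $x_i$ can be labelled as $x_\lambda$ by its weights in such a way that $\Gamma$ acts through the Weyl group and
\begin{equation}\label{rel}
\sum n_\lambda\lambda=0,\quad\sum n_\lambda=0\quad\Longrightarrow\quad\sum n_\lambda x_\lambda=0\qquad(n_\lambda\in\Z).
\end{equation}
\end{prop}

\begin{proof}
At a very general point the differences $x_i-x_j$ are not torsion, so the identity component of $\Delta$ has $N$ distinct characters on $V$. Its centraliser in $G_X^\circ$ is then diagonal, and is a maximal torus. By (a) and (b), $\Gamma$ acts through the Weyl group of this torus. Hence the weights are simple and form one orbit, which gives the first claim.

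Let $T$ be the corresponding maximal torus of $G_X^*$. An element of $\Delta$ normalises $G_X^*$ and centralises $T$, so it acts on $G_X^*$ as conjugation by an element of $T$. By Schur's lemma $\Delta\subset\C^*\cdot T$. This gives (\ref{rel}) at a very general point, and hence everywhere.
\end{proof}

The sum $\sum_\lambda x_\lambda$ factors through $\PP$ and so is constant. Therefore $\lambda\mapsto x_\lambda$ extends to an additive map $t\mapsto x_t$ from the lattice generated by the weights to the morphisms $\tL\to A$ modulo constants. If the set of weights is stable under $\lambda\mapsto-\lambda$, then $x_\lambda+x_{-\lambda}$ is constant and $X$ is symmetric.

We call a morphism $u:\tL\to A$ {\it Legendrian} if $\xi(du)=0$ at the general point, where $\xi$ is the image of this point in $\PP$. All integer combinations of the $x_\lambda$ are Legendrian. Write $\dim u$ for the dimension of the image; it is at most $g-1$. The following lemma is a form of the non-degeneracy and Segre class arguments of \cite{D,JKLM}.

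\begin{Lemma}\label{sum}
Let $u,v$ be Legendrian and $Z=u(\tL)$.

{\rm (i)} If $u$ is not constant, then $Z$ lies in no translate of a proper abelian subvariety.

{\rm (ii)} For some $\gamma\in\Gamma$ we have $\dim(u+v\circ\gamma)\ge\min(\dim u+\dim v,\,g-1)$.
\end{Lemma}

\begin{proof}
The image of $(u,\xi)$ has dimension $g-1$, so it is the whole conormal variety of $Z$, which is thus finite over $\PP$. Let $E\subset\operatorname{Lie}A$ be a subspace, and suppose that $E+T_zZ$ has codimension $c>0$ for general $z\in Z$. The conormal pairs $(z,\xi)$ with $\xi|_E=0$ form a set of dimension at least $\dim Z+c-1$ and, by finiteness, at most $g-1-\dim E$. It follows that always
$$\dim(E+T_zZ)=\min(\dim E+\dim Z,\,g).$$
This gives (i). It also gives $\dim(Z+W)=\min(\dim Z+\dim W,\,g)$ for every irreducible $W\subset A$.

For (ii), let $e$ be the minimum in question, $i=\dim u$ and $j=e-i$. On $\tL\times\tL$ let $H$ be the pullback of an ample class under $(y,y')\mapsto u(y)+v(y')$, and let $h_1,h_2$ be the two pullbacks of $h$. The preimage of the diagonal of $\PP\times\PP$ is the union of the graphs of the elements of $\Gamma$. So the class $\sum_a h_1^ah_2^{g-1-a}$ is a combination of these graphs. Its intersection with $H^eh_1^{g-1-e}$ is a sum of non-negative terms, one of which is
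$$H^e\,h_1^{g-1-i}\,h_2^{g-1-j}.$$
General linear sections of $\tL$ of dimensions $i$ and $j$ are mapped by $u$ onto $Z$ and by $v$ onto a variety $W$ of dimension $j$. Since $\dim(Z+W)=e$, this term is positive. Hence $H^e$ is non-zero on one of the graphs.
\end{proof}

\begin{prop}\label{simple}
If $\operatorname{Alb}X\to A$ is an isogeny, then the Lie algebra of $G_X^*$ is simple.
\end{prop}

\begin{proof}
Otherwise $V=V_1\otimes V_2$ with $\dim V_i\ge2$, the weights are pairs $(\lambda,\mu)$, and $\Gamma$ acts on each entry separately. The map $y_\lambda=\sum_\mu x_{(\lambda,\mu)}$ is invariant under the stabiliser of $(\lambda,\mu)$, so it descends to $\Lambda$. Since $\operatorname{Alb}\Lambda=\operatorname{Alb}X$, there are $n>0$ and $\varphi\in\operatorname{End}A$ with
$$n\,y_\lambda=\varphi(x_{(\lambda,\mu)})+\mathrm{const}.$$
By transitivity this holds for all $(\lambda,\mu)$ with the same $\varphi$. Thus $\varphi$ is constant on the image of $x_{(\lambda,\mu)}-x_{(\lambda,\mu')}$, and $\varphi=0$ by Lemma \ref{sum}(i). Then all $y_\lambda$ are constant. But by (\ref{rel}) the map $y_\lambda-y_{\lambda'}$ equals $(\dim V_2)(x_{(\lambda,\mu)}-x_{(\lambda',\mu)})$, which is not constant for $\lambda\neq\lambda'$.
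\end{proof}

\section{Exterior powers and symmetric products of curves}

In this section we prove Theorem \ref{wedge}. The weights are now the $k$-element subsets $I\subset\{1,\dots,m\}$, and $N=\binom mk$. The group $\Gamma\subset S_m$ is transitive on these subsets, and hence on the indices. By (\ref{rel}) the maps
$$u_{ij}=x_{J\cup i}-x_{J\cup j},\qquad z_i=\sum_{j\ne i}u_{ij}$$
do not depend on the $(k-1)$-element set $J\not\ni i,j$. They are permuted by $\Gamma$ according to their indices, and
\begin{equation}\label{zi}
z_i-z_j=m\,u_{ij},\qquad\sum_{i\in I}z_i=m\,x_I+\mathrm{const}.
\end{equation}
All $z_i$ have the same image $Z$, of some dimension $\delta\ge1$.

We use Young's rule in the following form: for $j\le m/2$, the irreducible representations of $S_m$ with a non-zero $S_j\times S_{m-j}$-invariant vector are those of shape $(m-i,i)$, $0\le i\le j$.

\subsection*{Codimension at least two}

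Here $d\le g-2$. The key observation is that the partial sums in (\ref{zi}) cannot have larger images than the full sum.

\begin{Lemma}\label{partial}
If $|J|\le k$, then $\dim\sum_{i\in J}z_i\le d$.
\end{Lemma}

\begin{proof}
Fix $\eta\in H^0(A,\Omega_A^{d+1})$. The form $(\sum t_iz_i)^*\eta$ is a homogeneous polynomial of degree $d+1$ in $t\in\Z^m$. It therefore defines a $\Gamma$-equivariant linear map $\Phi$ from $\Sym^{d+1}\C^m$ to the regular $(d+1)$-forms on the smooth locus of $\tL$.

Suppose that $P\in\Sym^{d+1}\C^m$ is fixed by the stabiliser in $S_m$ of a $k$-element set $I$. Then $\Phi(P)$ is fixed by the stabiliser $\Gamma_I\subset\Gamma$, and descends to a regular form on $\Lambda=\tL/\Gamma_I$. Since $\Lambda$ is a projective bundle over a variety of dimension $d$, this form is zero.

As $I$ varies, such vectors $P$ span the sum of the isotypic components of shapes $(m-i,i)$, $i\le k$. By Young's rule this sum contains $(\sum_{i\in J}e_i)^{d+1}$, where $e_i$ is the standard basis of $\C^m$. Hence $(\sum_{i\in J}z_i)^*\eta=0$ for all $\eta$.
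\end{proof}

Suppose that $w=\sum_{i\in J}z_i$ has dimension $j\delta$, where $j=|J|<k$. By Lemma \ref{sum}(ii), for some index $l$
$$\dim(w+z_l)\ge\min((j+1)\delta,\,g-1).$$
The right hand side exceeds $j\delta$, because $j\delta\le d<g-1$. So $l\notin J$, since otherwise $w+z_l$ would factor through $Z^j$. Now Lemma \ref{partial} gives $\dim(w+z_l)\le d<g-1$, and therefore $\dim(w+z_l)=(j+1)\delta$. By induction and (\ref{zi}) we obtain $d=k\delta$.

We finish as in \cite{JKLM}. The maps $z_i$, $i\in I$, define a morphism $\Lambda\to\Sym^kZ$. Its composition with the sum map to $A$ is $(x,\xi)\mapsto mx+\mathrm{const}$. By dimension, this morphism is surjective and the sum map is generically finite. So the general fibre of the projective bundle $\Lambda\to X$ is contracted, and hence every fibre is. The resulting map $X\to\Sym^kZ$ is finite and birational, because multiplication by $m$ is finite and birational on a variety with trivial stabiliser. Thus $X\cong\Sym^k\widetilde Z$, where $\widetilde Z$ is the normalisation of $Z$. Since $X$ is smooth, $\delta=1$.

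\subsection*{Divisors}

Now $\Lambda=X$, and the class $D$ of $X$ in $A$ restricts to $h$. We have
\begin{equation}\label{six}
N=D^g=g!\,\chi(A,\mathcal O(X))\equiv0\pmod6.
\end{equation}
We will show that $(m,k)=(4,2)$. Then $g=3$ and $X$ is a smooth theta divisor, so it is the symmetric square of a curve of genus $3$.

Let $E\subset\Q^m$ be the space of vectors with zero sum, with its usual norm. The weights $\lambda_I\in E$ have $|\lambda_I|^2=k(m-k)/m$. The space of quadratic forms on $E$ is the sum of the representations of shapes $(m)$, $(m-1,1)$ and $(m-2,2)$. The last two occur in the permutation representation on $k$-element sets, on which $\Gamma$ is transitive. Hence they contain no $\Gamma$-invariants, and every $\Gamma$-invariant quadratic form is a multiple of $|t|^2$. In particular, for $\alpha\in H^2(A,\Q)$
\begin{equation}\label{trace}
(x_t^*\alpha)\,h^{g-2}=c(t)\,\frac{|\Gamma|}N\,(\alpha\cdot D^{g-1}),\qquad c(t)=\frac{|t|^2}{|\lambda_I|^2},
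\end{equation}
since the left hand side is such a form, and the equality holds for $t=\lambda_I$.

\begin{Lemma}\label{prop}
If $m\ne2k$ or $g\ge4$, then $x_t^*D=c(t)h$ in $H^2(\tL,\Q)$.
\end{Lemma}

\begin{proof}
Decompose the $H^2(\tL,\Q)$-valued quadratic form $q(t)=x_t^*D$ as $q_0+q_1+q_2$ according to the three shapes. We have $q(\lambda_I)=h$ for all $I$. Evaluation at the weights is $S_m$-equivariant, so $q_1$ and $q_2$ vanish at all $\lambda_I$. The form $(t_1-t_2)(t_3-t_4)$ does not vanish at all weights, so $q_2=0$.

Write $q_1=\sum b_it_i^2$ with $\sum b_i=0$, and put $b_I=\sum_{i\in I}b_i$. Then $q_1(\lambda_I)=(1-2k/m)b_I$, so $q_1=0$ if $m\ne2k$. If $m=2k$, then by $\Gamma$-equivariance $b_I=x_I^*b$ for one class $b\in H^2(X,\Q)$. Passing to the complement of $I$ changes the sign of $b_I$, and corresponds to the involution $x\mapsto a-x$ of $X$. For $g\ge4$ this involution acts trivially on $H^2(X,\Q)=H^2(A,\Q)$. Hence $b=0$ and $q_1=0$.
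\end{proof}

For some $i\ne j$ the image $Y$ of $u=u_{ij}$ is a divisor. For $g\ge4$ this follows from Lemma \ref{prop}. For $g=3$ it follows from Lemma \ref{sum}(ii) applied to $z_1$ and $-z_1$. Put
$$c=c(e_i-e_j)=\frac{2m}{k(m-k)}.$$
The differential of the equation of $Y$ is proportional to $\xi$, so it gives a non-zero section of $u^*\mathcal O(Y)\otimes\mathcal O(-h)$. Intersecting with $h^{g-2}$ and using (\ref{trace}) and $h^{g-1}=|\Gamma|$, we get
$$N\le c\,(Y\cdot D^{g-1}).$$
On the other hand, $u$ is invariant under the stabiliser of $(i,j)$ in $\Gamma$, so its degree over $Y$ is at least $|\Gamma|/m(m-1)$. By (\ref{trace}) we have $(u^*D)h^{g-2}=c|\Gamma|$, and the Khovanskii--Teissier inequality gives $(u^*D)^{g-1}\le c^{g-1}|\Gamma|$. Therefore $Y\cdot D^{g-1}\le m(m-1)c^{g-1}$, and
\begin{equation}\label{key}
\binom mk\le m(m-1)\left(\frac{2m}{k(m-k)}\right)^{g}.
\end{equation}

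If $k\ge4$, or $k=3$ and $m\ge9$, then $c\le1$ and $\binom mk>m(m-1)$, contradicting (\ref{key}). If $k=3$ and $m=6,7,8$, then $N=20,35,56$, contradicting (\ref{six}).

It remains to exclude $k=2$, $m\ge5$. By (\ref{rel}) the maps $v_i=x_{\{i,j\}}+x_{\{i,l\}}-x_{\{j,l\}}$ do not depend on $j,l$, and they are pairwise distinct. By Lemma \ref{prop}
$$v_1^*D=\frac{2(m-1)}{m-2}\,h,$$
so the image $Y'$ of $v_1$ is a divisor. A general point of $Y'$ determines $\xi$. Hence the quotient of $\tL$ by the stabiliser of the index $1$, which has degree $m$ over $\PP$, maps birationally onto $Y'$. Thus
$$Y'\cdot D^{g-1}=m\left(\frac{2(m-1)}{m-2}\right)^{g-1}$$
is an integer, and $(m-2)^{g-1}$ divides $2^{g-1}m$. This is impossible for odd $m\ge5$. For $m=2l\ge6$ it means that $(l-1)^{g-1}$ divides $2$, which is impossible as $g\ge3$. This completes the proof of Theorem \ref{wedge}.

\section{Spin and exceptional groups}

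Let $X$ be as in Theorem \ref{big}. By the Lefschetz theorem and Propositions \ref{dict} and \ref{simple}, $V$ is a minuscule representation of an almost simple group. If $G_X^*$ is one of $SL(V)$, $SO(V)$, $Sp(V)$, then it is the one stated in the theorem. Indeed, this follows from (c) and the fact that a self-dual $V$ forces $X$ to be symmetric.

By the classification, the other possibilities are the exterior powers of Section 4, the spin and half-spin representations of dimension at least $8$, and the representations of $E_6$ and $E_7$ of dimensions $27$ and $56$.

If $r=1$, then by (\ref{six}) only exterior powers can occur. We have seen that only $\bigwedge^2\C^4$ does, and its group is $SO_6$. So from now on $r\ge2$, and (\ref{ext}) gives
\begin{equation}\label{low}
a_0\ge d+1,\qquad N>2^d(d+1).
\end{equation}

\subsection*{Exterior powers}

By Theorem \ref{wedge} we have $X\cong\Sym^dC$, and $C$ has genus $g$ since $b_1(X)=2g$. By Macdonald \cite{M}, the canonical class is $\theta+(g-d-1)\eta$. Here $\theta$ is a sum of products of classes of degree one, while the class $\eta$ of $\Sym^{d-1}C$ is not in the span of such products. Since $g-d-1=r-1\ne0$, the canonical class does not come from $H^2(A,\Q)$, a contradiction.

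\subsection*{Spin groups}

By (d) there is a rational cocharacter $v$ of $G_X^*$ such that exactly $a_p$ weights satisfy $\lambda(v)=p-d/2$. The roots are differences of weights, so they take integer values on $v$.

For a half-spin representation of $Spin_{2m}$, where we may assume $m\ge5$, the numbers $\lambda(v)$ are
$$\tfrac12(\pm v_1\pm\dots\pm v_m)$$
with an even number of minus signs. The $v_i$ are either all integers or all halves of odd integers. The spin representation of $Spin_{2m-1}$, $m\ge4$, is described in the same way with integer $v_i$ and $v_m=0$. In all cases
$$\sigma^2=\tfrac14\sum v_i^2,\qquad d\le\sum|v_i|.$$
If the $v_i$ are integers, then $\sigma^2\ge d/4$, contradicting (\ref{var}).

Suppose that they are not. If $m$ is odd, then $\sum_\lambda\lambda(v)^m$ is a non-zero multiple of $v_1\cdots v_m$, contradicting $a_p=a_{d-p}$. So $m$ is even, and $V$ carries an invariant $(-1)^{m/2}$-symmetric form. Then $X$ is symmetric, and $d\equiv m/2\pmod2$ by (c).

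Since $a_d>1$, the signs of the $v_i$ themselves do not form an allowed pattern. So the largest $\lambda(v)$ is obtained by changing the sign at one entry of least absolute value. Thus
$$d=\sum|v_i|-2\min|v_i|\ge\frac m2-1,\qquad a_0=a_d\le m\le2d+2.$$
If all $|v_i|=1/2$, then $d=m/2-1$, which has the wrong parity. So some $|v_i|\ge3/2$, and
$$\sigma^2\ge\frac14\Big(\frac12\sum|v_i|+\frac32\Big)\ge\frac{d+4}8.$$
The second inequality in (\ref{var}) now gives $r\ge3+d/4$, so $r\ge4$. But then (\ref{ext}) gives $a_0\ge\binom{d+3}3>2d+2$, a contradiction.

\subsection*{The group $E_7$}

The representation is symplectic, so $X$ is symmetric and $d$ is odd. By (\ref{low}) we have $d=3$ and $4\le a_0\le6$. With roots of squared length $2$, the cocharacter $v$ satisfies
$$12|v|^2=\sum_\lambda\lambda(v)^2=\frac92a_0+\frac12(28-a_0)=14+4a_0\in\{30,34,38\}.$$
But $v$ lies in the dual of the $E_7$ lattice, so $|v|^2\in2\Z\cup(\frac32+2\Z)$ and $12|v|^2\equiv0$ or $18\pmod{24}$. This is a contradiction.

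\subsection*{The group $E_6$}

By (\ref{low}) and (\ref{ext}) we have $d=2$ and $\binom{g-1}2\le6$, so $g=4$ or $5$. Let $s\in H_2(A,\Z)=\bigwedge^2H_1(A,\Z)$ be the class of a canonical divisor of $X$. It is non-degenerate, because $K_X$ is ample and $H^1(A)=H^1(X)$. For $\alpha\in H^2(A)$ and $\beta\in H^4(A)$, taking traces along the Gauss map gives
$$\sum_\lambda x_\lambda^*\alpha=\langle\alpha,s\rangle\,h,\qquad\sum_\lambda x_\lambda^*\beta=\langle\beta,[X]\rangle\,h^2.$$
The quartic invariants of the Weyl group of $E_6$ form a one-dimensional space. Evaluating at a coroot, we find $\sum\lambda^4=\frac1{12}(\sum\lambda^2)^2$. Since $x_\lambda^*$ on $H^1(A)$ is linear in $\lambda$, the polarisation of this identity gives
$$[X]=\frac1{36}\cdot\frac{s\wedge s}2\in\textstyle\bigwedge^4H_1(A,\Q).$$

Let $\kappa\in H^2(A,\Q)$ restrict to $K_X$, so that $\kappa\cap[X]=s$. Contraction with $s\wedge s/2$ is an isomorphism $H^2(A,\Q)\to H_2(A,\Q)$, which sends the form dual to $s$ to $(g-1)s$. Hence
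$$K_X^2=\langle\kappa,s\rangle=\frac{36g}{g-1}.$$
For $g=4$ we get $K_X^2+\chi(X)=75$, contradicting Noether's formula.

For $g=5$ we have $b_2(X)=27-2+20=45=b_2(A)$. The map $H_2(X,\Z)\to H_2(A,\Z)$ is onto, so $H^2(A,\Z)$ is identified with $H^2(X,\Z)$ modulo torsion, and its intersection form is unimodular. Choose a basis of $H_1(A,\Z)$ with $s=\sum_{i=1}^5n_i\,e_i\wedge f_i$. The five classes $e_i^*\wedge f_i^*$ span an orthogonal direct summand, and each has square zero. A symmetric integer matrix of odd size with zero diagonal has even determinant, so this summand is not unimodular. This contradiction completes the proof of Theorem \ref{big}.

\section{Application: the Shafarevich conjecture}

We use the following form of the Lawrence--Venkatesh method. It combines the big monodromy criterion of \cite{JKLM} with the non-density theorem of \cite{KM}; for divisors both go back to \cite{LS}.

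\begin{Theorem}[\cite{JKLM,KM}]\label{LV}
Let $\mathcal S$ be a smooth $\mathcal O_{K,\Sigma}$-scheme of finite type with geometrically integral generic fibre. Let $\mathcal X\subset\mathcal A\times\mathcal S$ be a closed subscheme, smooth over $\mathcal S$ with geometrically connected fibres of dimension $d>0$. Assume that its geometric generic fibre $X$ has ample normal bundle, trivial stabiliser and $N>8$, and that:
\begin{itemize}
\item[(i)] $X$ is not a translate of a subvariety defined over $\bar K$;
\item[(ii)] $G_X^*$ is $SL(V)$, $SO(V)$ or $Sp(V)$;
\item[(iii)] $(-1)^d\chi(X\times X,\Omega^d_{X\times X})\le\frac12\chi(X\times X)$.
\end{itemize}
Then $\mathcal S(\mathcal O_{K,\Sigma})$ is not Zariski dense in $\mathcal S_K$.
\end{Theorem}

By the K\"unneth formula and Serre duality, (iii) is exactly the inequality (\ref{square}).

\begin{proof}[Proof of Theorem \ref{shaf}]
Let $\mathcal F$ be the set of subvarieties in question. They have the same Hilbert polynomial. If $d=1$, then by Faltings \cite{F} they belong to finitely many $K$-isomorphism classes of curves $C$. For each $C$ the degree is a positive definite form on the lattice $\operatorname{Hom}(\operatorname{Jac}C,A)$, so there are finitely many embeddings of the given degree up to translation.

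Let $d\ge2$. The elements of $\mathcal F$ are integral points of the quasi-projective Hilbert scheme $\mathcal H$ of smooth, geometrically connected subschemes of $\mathcal A$ with this Hilbert polynomial. Let $S$ be one of the finitely many irreducible components of the Zariski closure of $\mathcal F$ in $\mathcal H_K$. It is geometrically irreducible, as its $K$-points are dense. The complete intersections of divisors in the classes $\phi_i$ form a constructible subset of $\mathcal H_{\bar K}$. So the geometric generic fibre $X$ over $S$ is such a complete intersection.

We claim that $X$ is a translate of a subvariety defined over $\bar K$. Suppose not, and take a projective resolution of $S$. After enlarging $\Sigma$, it extends to a smooth $\mathcal O_{K,\Sigma}$-scheme $\mathcal S$ which is proper over $\mathcal H$. By the valuative criterion its integral points are dense.

The stabiliser $B$ of $X$ is finite. It is therefore a subgroup of $A$ defined over $K$, and it preserves the whole family. Enlarging $\Sigma$ again, we obtain a smooth family in $\mathcal A/B$ whose geometric generic fibre $X/B$ is a virtual complete intersection with trivial stabiliser. It satisfies (i) by assumption, (ii) by Theorem \ref{big} and (iii) by Proposition \ref{hodge}.

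By (\ref{six}) and (\ref{low}) it also has $N>8$, unless it is a theta divisor in an abelian threefold. In that case it is unique in its N\'eron--Severi class up to translation, contrary to (i). So Theorem \ref{LV} applies and contradicts the density of integral points. This proves the claim.

The translates of a fixed subvariety form a closed subset of $\mathcal H_{\bar K}$. Hence all members of $\mathcal F$ lying in $S$ are translates of one another over $\bar K$. Fix one of them, $X_0$, with stabiliser $B_0$. The translates of $X_0$ which are defined over $K$ correspond to the points of $(A/B_0)(K)$. By the Mordell--Weil theorem the image of $A(K)$ has finite index in this group, and the theorem follows.
\end{proof}

\end{document}
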